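# Generic HOMFLY-PT complexes and their symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach to a closed braid a complex which depends on parameters and specializes to triply graded link homology, to its $y$-ification, and to Rasmussen's spectral sequences $E(1)$ and $E(-1)$. We construct explicit isomorphisms between its specializations and show that they extend to an $\mathrm{SL}_2$-symmetry over $\mathbb Z$. As applications, the symmetry of HOMFLY-PT homology conjectured by Dunfield, Gukov and Rasmussen holds over the integers and over every field, and it identifies $E(1)$ with $E(-1)$.

## 1. Introduction

Let $\Bbbk$ be $\mathbb Z$ or a field, and let $\mathtt P=(z,y,U,V)$ be generic parameters, where $z=(z_c)$ and $y=(y_c)$ have one entry for each component $c$ of a link. To a closed braid diagram $D$ of this link we attach a complex $\mathcal M(D)$ of graded $\Bbbk[\mathtt P]$-modules, the *generic HOMFLY-PT complex*. Among its specializations are:

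- **KR:** the reduced Khovanov–Rozansky homology $\overline H(K;\Bbbk)$ of a knot [KR], [Kh], [Kr], at $(0,0,0,0)$;
- **GH:** the $y$-ified homology of Gorsky–Hogancamp [GH], at $(z,y,0,0)$;
- **Ra$_+$:** Rasmussen's spectral sequence $E(1)$ of a knot [Ra], at $(0,0,U,0)$;
- **Ra$_-$:** Rasmussen's spectral sequence $E(-1)$ of a knot [Ra], at $(0,0,0,V)$.

The parameters enter in four unrelated ways:

1. $z_c$ is the polynomial variable at a base point.
2. $y_c$ is the coefficient of the homotopy which slides this variable around $c$.
3. $U$ turns on the potential $x^2/2$.
4. $V$ is the Rees parameter of the truncation filtration on the Hochschild complex.

Nevertheless they form copies of the standard representation of $\mathrm{SL}_2$. In Rasmussen's grading conventions our main result reads as follows.

**Theorem.** (See Theorems 3.6 and 4.1.)

(a) For every link, $\mathcal M(D)$ is quasi-isomorphic to the complex obtained from it by substituting $(z,y,U,V)\mapsto(y,-z,V,-U)$ and reversing the quantum grading.

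(b) For every knot, $\overline H(K;\Bbbk)$ is a representation of the group scheme $\mathrm{SL}_2$ over $\Bbbk$. In particular,
$$\overline H^{i,j,l}(K;\Bbbk)\cong\overline H^{-i,\,j,\,l+2i}(K;\Bbbk).\tag{1.1}$$

(c) The isomorphism (1.1) extends to an isomorphism of spectral sequences $E(1)\cong E(-1)$.

Dunfield, Gukov and Rasmussen [DGR] conjectured the symmetry (1.1), together with differentials $d_1$ and $d_{-1}$ which it exchanges. Rasmussen constructed $E(1)$ and $E(-1)$ as the candidates for these differentials.

In characteristic zero, (1.1) is known by work of Oblomkov–Rozansky [OR], Gorsky–Hogancamp–Mellit [GHM] and Ho–Li [HL]. The proof in [GHM] establishes a hard Lefschetz theorem, which says nothing about torsion. Chandler and Gorsky [CG] use the resulting $\mathfrak{sl}_2$-action to *define* an operator $d_{-1}$ as the mirror image of $d_1$. To our knowledge, (1.1) was open over $\mathbb Z$ and in positive characteristic, and (c) was open even over $\mathbb Q$.

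The strategy resembles that of Ehrig, Stroppel and Tubbenhauer [EST]. They place several versions of Khovanov homology in one family with parameters and compare the specializations by an explicit coefficient map, read off from the diagram. Since that map is explicit it works integrally, where abstract arguments were available only over $\mathbb C$. Our coefficient map is read off from the order in which the link runs through its crossings. It gives an action of a Borel subgroup of $\mathrm{SL}_2$ over $\mathbb Z$. A skein induction then shows that this action extends.

Several ideas are borrowed as follows. The parameters $y_c$ go back to Batson–Seed [BS] and [GH]. Over $\mathbb Q$ and at $U=V=0$, the derivative of our coefficient map is a version of the operator $F_2$ of [GHM]. The reduction to unlinks through Koszul complexes is also modeled on [GH] and [GHM]. Our substitute for hard Lefschetz is the classical fact that representations of a reductive group are recovered from their restrictions to a Borel subgroup [CPSK], [Ja].

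We neither need nor prove that $\mathcal M(D)$ or the $\mathrm{SL}_2$-action is independent of $D$. It would be interesting to show this.

### 1.1. Conventions

Complexes have a cohomological degree $n$, a polynomial degree $q$ and a Hochschild degree $a$. Signs and commutators refer to the parity of $n$, and $\langle1\rangle$ raises $q$ by one. We put $r=n+q$. The degrees $(n,q,a)$ of the parameters are
$$z_c:(0,1,0),\qquad y_c:(2,-1,0),\qquad U:(2,-2,1),\qquad V:(0,0,1).$$
Thus every parameter has degree one for $a+r$. All our complexes are bounded below in this degree.

Let $W$ be the $\Bbbk$-span of the parameters. For a direct summand $W'\subset W$ we write $\mathrm{Kos}(W',C)=\Lambda W'\otimes C$ for the Koszul complex. It is quasi-isomorphic to $C/W'C$ if $C$ is free over $\mathrm{Sym}\,W'$. An operator of positive degree cannot be invertible on a nonzero module which is bounded below. Hence
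$$C\text{ is acyclic}\iff\mathrm{Kos}(W',C)\text{ is acyclic}.\tag{1.2}$$

The longer proofs are collected in Section 5.

## 2. Braids and complexes with parameters

### 2.1. Local complexes

Let $R=\Bbbk[x_1,\dots,x_m]$ with $q(x_i)=1$. On a bimodule, $x_i$ denotes the left and $x_i'$ the right action. Fix two neighboring strands, which we call $1$ and $2$, and let $B=R\otimes_{R^{(12)}}R$. With $\delta=x_1-x_2'$ we have, on both $R$ and $B$,
$$x_1+x_2=x_1'+x_2',\qquad (x_1-x_1')\,\delta=0.$$
There are bimodule maps $\mu\colon B\to R$, $1\mapsto1$, and $\Delta\colon R\langle1\rangle\to B$, $1\mapsto\delta$. Both composites are multiplication by $\delta$.

**Definition 2.1.** We define three complexes in degrees $n=-1,0$, each with a map $h$ in the direction opposite to its differential $d$:
$$T_+=(B\xrightarrow{\mu}R),\ h=\Delta;\qquad T_-=(R\langle1\rangle\xrightarrow{\Delta}B),\ h=\mu;\qquad T_0=(R\langle1\rangle\xrightarrow{\delta}R),\ h=\mathrm{id}.$$

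The first two are Rouquier's complexes. In all cases $h$ has degree $(n,q)=(-1,1)$ and
$$h^2=0,\qquad[d,h]=\delta,\qquad(x_1-x_1')h=0.\tag{2.1}$$
The map $f_-=(\mathrm{id},\mu)\colon T_-\to T_0$ commutes with $d$ and $h$. So its cone $T_C=T_-[1]\oplus T_0$, with the operator $(-h)\oplus h$, satisfies (2.1) as well.

**Lemma 2.2.** There is a homotopy equivalence $T_C\to T_+$ which commutes with $h$.

*Proof.* The map $f_+=(\Delta,\mathrm{id})\colon T_0\to T_+$ commutes with $d$ and $h$. Let $\psi\colon T_-\to T_+$ be the identity of $B$, which has degree $-1$. Then $[d,\psi]=f_+f_-$ and $h\psi=0=\psi h$. Hence $(\psi,f_+)$ commutes with $d$ and $h$. It is termwise split surjective, and its kernel is the cone of the identity of $R\langle1\rangle$. ∎

### 2.2. Diagrams and passes

A *diagram* $D$ is a closed braid diagram on $m\ge1$ strands whose crossings are labeled by $+,-,0$ or $C$. It is *ordinary* if all labels are $\pm$. Its components do not depend on the labels. If $D$ has $|D|$ crossings and $\ell$ components, we put
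$$g(D)=\tfrac12(|D|-m+\ell)\in\mathbb Z.$$

Let $(T(D),d)$ be the tensor product over $R$ of the local complexes. Symmetric polynomials act centrally on it. In particular, the operators $\delta_i=x_i'-x_i$ sum to zero. Set
$$E(D)=\Lambda[\theta_2,\dots,\theta_m]\otimes T(D),\qquad\partial=\sum_{i\ge2}\delta_i\theta_i,\qquad d_0=d+\partial,$$
where $\theta_i$ has degree $(n,q)=(1,-1)$. Let $h_i$ be contraction with $\theta_i$ for $i\geq 2$, and let $h_1=-\sum_{i\ge2}h_i$. Then $[\partial,h_i]=\delta_i$ for all $i$.

A *pass* is a closing arc of the braid or one of the two strands at a crossing. Each pass $p$ runs from an edge with variable $x_p^{\rm in}$ to an edge with variable $x_p^{\rm out}$, and it carries an odd operator $h_p$:

- the $i$th closing arc runs from $x_i$ to $x_i'$ and carries $h_i$;
- at a crossing, the pass from $x_2'$ to $x_1$ carries $h$, and the pass from $x_1'$ to $x_2$ carries $-h$.

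The $h_p$ square to zero, anticommute with each other and commute with all edge variables. Moreover,
$$[d_0,h_p]=x_p^{\rm out}-x_p^{\rm in}.\tag{2.2}$$
For a component $c$ we define $\eta_c=\sum_{p\in c}h_p$. We also put
$$\kappa=\sum_{j=1}^m\Big(x_j-\sum_{i<j}\delta_i\Big)h_j .$$

The complex $E(D)$ and all these operators arise by base change from $\mathbb Z$, where $E(D)$ is torsion free. So identities between them can be checked over $\mathbb Q$.

**Lemma 2.3.** We have $[d_0,\eta_c]=0$ and $[d,\kappa]=0=[\partial,\kappa]$.

*Proof.* The first claim follows by summing (2.2) around $c$, and the second is clear. Finally, $[\partial,\kappa]=\sum_jx_j\delta_j-\sum_{i<j}\delta_i\delta_j$. Twice this expression equals $\sum_j(x_j'^2-x_j^2)-(\sum_j\delta_j)^2=0$. ∎

### 2.3. The generic complex

From now on diagrams are *marked*: the components are ordered, and each component $c$ has a base edge. We let $z_c$ act by the variable of this edge.

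Let $E^k\subset E(D)$ be the part of degree $k$ in the $\theta_i$, and let
$$\tau_k=\bigoplus_{j<k}E^j\ \oplus\ \ker(\partial|_{E^k}).$$

**Definition 2.4.** Let $u$ have degree $(2,-2,0)$ and put $U=uV$. The *generic HOMFLY-PT complex* is
$$\mathcal M(D)=\Big(\bigoplus_{k\ge0}\tau_kV^k\Big)[y,U]\ \subset\ E(D)[y,u,V],\qquad d_{\mathtt P}=d_0+\sum_cy_c\eta_c+u\kappa .$$
The degree $a$ is the exponent of $V$ in $E(D)[y,u,V]$. The *weight* is $w=q+a-g(D)$.

**Lemma 2.5.** $\mathcal M(D)$ is a complex of $\Bbbk[\mathtt P]$-modules, free over $\Bbbk[y,U,V]$. Its differential has degree $(1,0,0)$.

*Proof.* Lemma 2.3 gives $d_{\mathtt P}^2=0$. The edge variables, $d$, $\partial$ and all $h_p$ preserve $\tau_k$. The operator $\kappa$ lowers the $\theta$-degree and anticommutes with $\partial$. Hence $\kappa\tau_k\subset\tau_{k-1}$, and $u\kappa=UV^{-1}\kappa$ preserves $\mathcal M(D)$.

For freeness, note that $\tau_k/\tau_{k-1}\cong\partial E^{k-1}\oplus\ker(\partial|_{E^k})$. Both summands are submodules of a free $\Bbbk$-module, and so they are free. ∎

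### 2.4. Known specializations

Write $\mathrm{HH}(D)=H(E(D),\partial)$, with $a$ given by the $\theta$-degree. This is the termwise Hochschild cohomology of $T(D)$, with one exterior variable removed. Let $\bar\eta_c$ be the part of $\eta_c$ which comes from crossings.

**Proposition 2.6.** The projections $\tau_k/\tau_{k-1}\to\mathrm{HH}^k(D)$ define a quasi-isomorphism
$$\mathcal M(D)/(V)\longrightarrow\Big(\mathrm{HH}(D)[y,U],\ d+\sum_cy_c\bar\eta_c+U\kappa\Big).$$

*Proof.* The projections commute with $d$, with $\kappa$ and with the operators $h$ of the crossings. They kill $\partial\tau_k$ and all $h_i\tau_k$. So we have a chain map. Modulo $(y,U)$ its kernel is a bounded double complex which is acyclic for $\partial$. Now apply (1.2). ∎

At $U=0$ the right-hand side is the complex which defines $y$-ified homology.

Suppose that $D$ is an ordinary diagram of a knot $K$, and put $\overline E=E(D)/(z)$. The defining relations of $T(D)$, as well as $d$ and $\partial$, involve only differences of edge variables. Hence $E(D)=\overline E[z]$ as a double complex, and $\mathcal M(D)$ is free over $\Bbbk[\mathtt P]$. We define
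$$\overline{\mathcal M}(D)=\mathcal M(D)/(z,y).$$
Its specializations are as follows.

- $\overline{\mathcal M}(D)/(U,V)$ has cohomology $H(H(\overline E,\partial),d)=\overline H(K;\Bbbk)$.
- The Bockstein spectral sequence of $U$ on $\overline{\mathcal M}(D)/(V)$ is the spectral sequence of the double complex $(H(\overline E,\partial),d,\kappa)$. This is $E(1)$. Indeed, over $\mathbb Q$ the operator $\kappa$ is $\partial$-homotopic to $\frac12\sum_j(x_j+x_j')h_j$, see (3.2). The latter is Rasmussen's differential for the potential $x^2/2$.
- The Bockstein spectral sequence of $V$ on $\overline{\mathcal M}(D)/(U)$ is that of the filtration $\tau$ on $(\overline E,d+\partial)$. By décalage [De, §1.3], this is the spectral sequence of the double complex $(\overline E,\partial,d)$ from its second page on. This is $E(-1)$.

Here we use Khovanov's translation [Kh] from matrix factorizations to bimodules. Rasmussen works over $\mathbb Q$; for other $\Bbbk$ we take these descriptions as the definitions of $E(\pm1)$.

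Rasmussen's degrees are $i=2w$ and, up to overall shifts, $j=2a$ and $l=2(n-a)$. So (1.1) says that one can reverse $w$ while keeping $a$ and $r$.

The following is the only place where we use topological invariance. Its proof is in Section 5.1.

**Lemma 2.7.** If an ordinary diagram $D$ represents an unlink, then the cohomology of $\mathrm{Kos}(W,\mathcal M(D))$ is concentrated in weight zero.

## 3. Isomorphisms between specializations

### 3.1. The coefficient map

For a list $P$ of passes we put
$$\xi(P)=\sum_{p\in P}h_p,\qquad e(P)=\sum_{p\text{ before }p'}h_ph_{p'}.$$
We regard these as elements of the exterior algebra over $\mathbb Z$ with one generator for each crossing and each closing arc. This algebra acts on $E(D)$ and on $\mathcal M(D)$.

Let $A$ be the list of closing arcs $1,\dots,m$. Let $P_D$ be the list of all passes, obtained by traversing the components in order, each from its base edge.

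**Lemma 3.1.** The element $\omega(D)=\frac12\big(e(A)-e(P_D)\big)$ has integer coefficients, and
$$[d_0,\omega(D)]=\sum_cz_c\eta_c-\kappa.\tag{3.1}$$

*Proof.* The element $e(P)$ is the quadratic part of the ordered product $\prod_{p\in P}(1+h_p)$. Modulo $2$ the factors commute, and the two factors from each crossing cancel. Hence $e(P_D)\equiv e(A)$ modulo $2$.

By (2.2), the coefficient of $h_p$ in $[d_0,e(P)]$ is the sum of $x^{\rm out}-x^{\rm in}$ over the passes before $p$, minus the same sum over the passes after $p$. Since $\sum_i\delta_i=0$, this gives
$$[d_0,e(A)]=\sum_j\Big(\delta_j+2\sum_{i<j}\delta_i\Big)h_j=\sum_j(x_j+x_j')h_j-2\kappa.\tag{3.2}$$
For $P_D$ both sums telescope, and we get
$$[d_0,e(P_D)]=\sum_p(x_p^{\rm in}+x_p^{\rm out})h_p-2\sum_cz_c\eta_c.$$
A crossing contributes $(x_1+x_2'-x_2-x_1')h=2(x_1-x_1')h=0$ to the first sum. So that sum equals $\sum_j(x_j+x_j')h_j$, and (3.1) follows. ∎

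Write $\omega=\omega(D)$ as an integral combination $\sum\omega_{bb'}h_bh_{b'}$ of products of generators. Then $\exp(\varepsilon\omega)=\prod(1+\varepsilon\omega_{bb'}h_bh_{b'})$ is defined over $\mathbb Z[\varepsilon]$. Let $\sigma_\varepsilon$ be the substitution
$$y_c\mapsto y_c+\varepsilon z_c,\qquad u\mapsto u-\varepsilon,\qquad\text{so that}\quad U\mapsto U-\varepsilon V.$$
The *coefficient map* is $\varphi_\varepsilon=\exp(\varepsilon\omega)\,\sigma_\varepsilon$.

Let $\mathbf G=\mathrm{SL}_2$ over $\Bbbk$, with upper triangular subgroup $\mathbf B$. We let $\mathbf G$ act on $W$ so that the pairs $(z_c,y_c)$ and $(V,-U)$ are standard bases. The Weyl element $s$ then acts by
$$(z,y,U,V)\mapsto(y,-z,V,-U).$$

**Theorem 3.2.** The maps $\varphi_\varepsilon$ and the weight grading define a rational $\mathbf B$-action on $\mathcal M(D)$. It commutes with $d_{\mathtt P}$, preserves $a$, $r$ and the parity, and is compatible with the action on $\Bbbk[\mathtt P]$.

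*Proof.* The operators $\omega$ and $\sigma_\varepsilon$ preserve $\mathcal M(D)$ and commute with each other. Hence $\varphi_\varepsilon\varphi_{\varepsilon'}=\varphi_{\varepsilon+\varepsilon'}$. Each $\varphi_\varepsilon(v)$ is polynomial in $\varepsilon$, and the coefficient of $\varepsilon^k$ in $\varphi_\varepsilon$ has degree $(-2k,2k,0)$. This gives the action.

By (3.1),
$$\sigma_\varepsilon d_{\mathtt P}\sigma_\varepsilon^{-1}=d_{\mathtt P}+\varepsilon[d_0,\omega].$$
The operator $[d_{\mathtt P},\omega]=[d_0,\omega]$ commutes with $\omega$. So conjugation by $\exp(\varepsilon\omega)$ subtracts $\varepsilon[d_0,\omega]$ again. ∎

### 3.2. Extending the action

A rational $\mathbf B$-module $C$ defines a $\mathbf G$-equivariant quasi-coherent sheaf $\mathcal L(C)$ on $\mathbf G/\mathbf B=\mathbb P^1$, with fiber $C$ at the base point. The functor $\mathcal L$ is exact. If $N$ is a $\mathbf G$-module which is free over $\Bbbk$, the *tensor identity* gives $\mathcal L(N\otimes C)\cong N\otimes\mathcal L(C)$. See [Ja, I.3 and I.5].

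For a complex $C$ of $\mathbf B$-modules, let $\check{\mathrm C}(C)$ be the total Čech complex of $\mathcal L(C)$ for the two standard charts. Evaluation at the base point is a chain map
$$\mathrm{ev}\colon\check{\mathrm C}(C)\to C$$
which preserves weights. If $C$ has a compatible $\Bbbk[\mathtt P]$-action, then so has $\check{\mathrm C}(C)$, by the tensor identity, and $\mathrm{ev}$ is linear.

**Definition 3.3.** The complex $C$ is *good* if $\mathrm{ev}$ is a quasi-isomorphism.

**Lemma 3.4.**

(a) Goodness is preserved by $\mathbf B$-equivariant quasi-isomorphisms. If two terms of a short exact sequence are good, then so is the third.

(b) $C$ is good if and only if the $\mathbf B$-action on $H(C)$ extends to $\mathbf G$. This holds in particular if $H(C)$ is concentrated in weight zero.

(c) Let $W'\subset W$ be a $\mathbf G$-stable direct summand. Then $C$ is good if and only if $\mathrm{Kos}(W',C)$ is good.

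*Proof.* Sections of $\mathcal L$ over an affine open set form an exact functor, which gives (a).

For (b), put $H=H(C)$. Exactness also gives a sequence
$$0\to H^1(\mathbb P^1,\mathcal L(H))\to H(\check{\mathrm C}(C))\to H^0(\mathbb P^1,\mathcal L(H))\to0,$$
and $\mathrm{ev}$ factors through the last term. If $C$ is good, then $H$ is therefore isomorphic to the $\mathbf G$-module $H^0(\mathbb P^1,\mathcal L(H))$. Conversely, if the action extends, then $\mathcal L(H)\cong H\otimes\mathcal O_{\mathbb P^1}$. This sheaf has global sections $H$ and no higher cohomology. Finally, $\mathbf B$ acts trivially on a module of weight zero.

For (c), the tensor identity shows that the cone of $\mathrm{ev}$ for $\mathrm{Kos}(W',C)$ is the Koszul complex of the cone of $\mathrm{ev}$ for $C$. Apply (1.2). ∎

**Proposition 3.5.** $\mathcal M(D)$ is good for every ordinary marked diagram $D$.

This is the heart of the paper, and it is proved in Section 5.2.

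### 3.3. Consequences

**Theorem 3.6.** Let $D$ be an ordinary marked diagram. There is a graded quasi-isomorphism $\mathcal M'\to\mathcal M(D)$ of complexes of $\Bbbk[\mathtt P]$-modules, and a chain automorphism $\mathbf s$ of $\mathcal M'$, such that
$$\mathbf s(fv)=s(f)\,\mathbf s(v)\qquad\text{for all }f\in\Bbbk[\mathtt P].$$
The map $\mathbf s$ preserves $a$ and $r$ and reverses $w$.

*Proof.* Take $\mathcal M'=\check{\mathrm C}(\mathcal M(D))$ and use Proposition 3.5. The Weyl element exchanges the two charts, so it acts on the Čech complex of any equivariant sheaf. It inverts the torus and hence reverses weights. ∎

**Corollary 3.7.** The $y$-ified homology of any link over $\Bbbk$ is a rational $\mathbf G$-module, compatibly with the action of $\Bbbk[z,y]$. In particular it is symmetric under $w\mapsto-w$.

*Proof.* Apply Lemma 3.4(b) and (c) to the span of $U$ and $V$, and use Proposition 2.6. ∎

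## 4. Knot invariants

Let $D$ be an ordinary diagram of a knot $K$. The projection $\mathrm{Kos}(\langle z,y\rangle,\mathcal M(D))\to\overline{\mathcal M}(D)$ is a $\mathbf B$-equivariant quasi-isomorphism. So $\overline{\mathcal M}(D)$ is good, and Theorem 3.6 holds for it over $\Bbbk[U,V]$ with the same proof.

**Theorem 4.1.** Each part of $\overline H(K;\Bbbk)$ with fixed $a$ and $r$ is a rational $\mathbf G$-module with weight grading $w$. The Weyl element gives the isomorphism (1.1), and it extends to an isomorphism from $E(1)$ to $E(-1)$ on all pages.

*Proof.* We have $\overline H(K;\Bbbk)=H(\mathrm{Kos}(\langle U,V\rangle,\overline{\mathcal M}(D)))$, so the first claim follows from Lemma 3.4.

The spectral sequence $E(1)$ belongs to the exact couple
$$H(\mathrm{Kos}(V,C))\xrightarrow{\ U\ }H(\mathrm{Kos}(V,C))\longrightarrow H(\mathrm{Kos}(\langle U,V\rangle,C))$$
for $C=\overline{\mathcal M}(D)$. Exchanging $U$ and $V$ gives the couple for $E(-1)$. A $\Bbbk[U,V]$-linear quasi-isomorphism changes neither couple, so we may replace $C$ by $\check{\mathrm C}(C)$. There $\mathbf s$ identifies $\mathrm{Kos}(V,-)$ with $\mathrm{Kos}(U,-)$ and carries the action of $U$ to that of $V$. Thus the two couples are isomorphic. ∎

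**Corollary 4.2.** Let $\lambda,\lambda'\in\Bbbk$ generate the unit ideal. The specialization of $\overline{\mathcal M}(D)$ at $(U,V)=(\lambda X,\lambda'X)$ does not depend on $(\lambda,\lambda')$, up to quasi-isomorphism of $(a,r)$-graded complexes over $\Bbbk[X]$.

*Proof.* The group $\mathrm{SL}_2(\Bbbk)$ acts transitively on such pairs. It is generated by $s$ and the upper unipotent matrices, which are realized by Theorems 3.6 and 3.2. ∎

**Example 4.3.** For the trefoil, $T_+^{\otimes3}$ is homotopy equivalent to
$$B\langle2\rangle\xrightarrow{\ \delta\ }B\langle1\rangle\xrightarrow{x_1-x_1'}B\xrightarrow{\ \mu\ }R,$$
and $g(D)=1$. The reduced homology has generators $v_\pm$ with $(a,r,w)=(0,0,\pm1)$ and $v_0$ with $(a,r,w)=(1,-1,0)$. The first two span the standard representation, and $v_0$ spans the trivial one. The differential of $E(1)$ sends $v_0$ to $\pm v_+$, and that of $E(-1)$ sends it to $\pm v_-$.

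## 5. Main proofs

### 5.1. Proof of Lemma 2.7

Let $H(D)=H(\mathrm{HH}(D),d)$. Define $H^{\rm full}(D)$ in the same way, but with all of $\theta_1,\dots,\theta_m$ and the differential $\sum_{i\geq1}\delta_i\theta_i=\sum_{i\ge2}\delta_i(\theta_i-\theta_1)$. Then $H(D)$ is a direct summand of $H^{\rm full}(D)$ as a weight graded $\Bbbk[z]$-module.

The module $H^{\rm full}(D)$ is unreduced HOMFLY-PT homology, which is a link invariant also over $\mathbb Z$ [Kr]. We recall the argument in order to follow the weights and the $\Bbbk[z]$-action. By (2.2), all edge variables on one component act in the same way.

**Braid moves.** The complexes $T_\pm$ satisfy the braid relations up to homotopy equivalence of bimodule complexes, over $\mathbb Z$ [Ro], [EK], [Kr]. The only shift in $q$ occurs in $T_\pm\otimes T_\mp\simeq R\langle1\rangle[1]$. It is compensated by the change of $g$ by one. Invariance under conjugation is the trace property of Hochschild cohomology.

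**Stabilization.** This does not change $g$. Call the new strand $2$, and put $S=\Bbbk[x_1,x_1',x_2]$ and $b=x_1-x_1'$. Suppressing the other strands, we have $R=S/(b)$, $B=S/(b\delta)$ and $\delta_2=b$.

The complex $N\xrightarrow{b}N\theta_2$ has kernel and cokernel $(R,R\theta_2)$ for $N=R$, and $(\delta R,R\theta_2)$ for $N=B$. It splits in the derived category, because $\mathrm{Ext}^2_S(R,R)=0$. So the termwise Hochschild cohomology of the stabilized diagram is an extension of two complexes, one from the kernels and one from the cokernels.

For $T_+$ the second complex is contractible. The first is the cone of $x_1-x_2$ on the old complex with $x_2$ adjoined, and so it is quasi-isomorphic to the old complex. For $T_-$ the roles are exchanged, and we get the old complex times $\theta_2$. Since $\theta_2$ has $q+a=0$, weights are preserved in both cases.

**Conclusion.** For the trivial braid, $H^{\rm full}$ is $\Bbbk[z]\otimes\Lambda[\theta_1,\dots,\theta_m]$. Hence for any unlink diagram, $H(D)$ is a summand of a free $\Bbbk[z]$-module with generators of weight zero. By Lemma 2.5 and Proposition 2.6, the cohomology of $\mathrm{Kos}(W,\mathcal M(D))$ is then $H(D)/(z)$. ∎

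### 5.2. Proof of Proposition 3.5

#### 5.2.1. The skein triangle

Fix a crossing of a marked diagram. Let $D_+,D_-,D_0,D_C$ be the diagrams with the four possible labels there. They have the same $g$, and $\eta_c$, $\kappa$ and $\omega$ are given by the same formulas for all four. So a chain map of local complexes which commutes with $h$ induces a $\mathbf B$-equivariant chain map of generic complexes.

We obtain an exact sequence
$$0\to\mathcal M(D_0)\to\mathcal M(D_C)\to\mathcal M(D_-)[1]\to0$$
and, from Lemma 2.2, a map $\mathcal M(D_C)\to\mathcal M(D_+)$. By Proposition 2.6 this map is a quasi-isomorphism modulo $(y,U,V)$. By (1.2) it is a quasi-isomorphism. Lemma 3.4(a) now gives:
$$\text{if }\mathcal M(D_0)\text{ is good, then }\mathcal M(D_+)\text{ is good}\iff\mathcal M(D_-)\text{ is good}.\tag{5.1}$$

#### 5.2.2. Removing a crossing labeled $0$

Let $D'$ be the oriented resolution of $D_0$ at the chosen crossing.

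**Lemma 5.1.** There is a marking of $D'$ such that $\mathcal M(D_0)$ is good whenever $\mathcal M(D')$ is good.

*Proof.* Let $p$ and $p'$ be the two passes at the crossing, with $p$ first in $P_{D_0}$. By the definition of $T_0$ we can write
$$E(D_0)=\Lambda[\nu]\otimes E(D'),\qquad h_p=\nu,\quad h_{p'}=-\nu,\quad d\nu=x_p^{\rm out}-x_p^{\rm in}.$$
The filtration $\tau$ on $E(D_0)$ is the one induced from $E(D')$. In $D'$ the edge entering $p$ is joined to the edge leaving $p'$, and the edge entering $p'$ is joined to the edge leaving $p$. We write $d'_{\mathtt P}$, $\omega'$ and $\varphi'_\varepsilon$ for the operators of $D'$. There are two cases.

**Split.** Both passes lie on one component $c$, with list $(P_1,p,Q,p',P_2)$.

In $D'$ we keep the name $c$ and the base edge for the component with list $(P_1,P_2)$. The other component $b$ has list $Q$. We base it at the edge leaving $p$ and place it directly after $c$.

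Deleting $p$ and $p'$ from $P_{D_0}$ subtracts $2\nu\,\xi(Q)$ from $e(P_{D_0})$. Moving $Q$ past $P_2$ then adds $2\xi(P_2)\xi(Q)$. Since $\xi(Q)=\eta_b$, we get
$$\omega(D_0)=\omega'-\tilde\nu\,\eta_b,\qquad\text{where }\tilde\nu=\nu-\xi(P_2).\tag{5.2}$$
By (2.2) we have $[d_0,\tilde\nu]=z_b-z_c$.

Let $W'$ be spanned by $z_b-z_c$ and $t=y_b-y_c$. This is a copy of the standard representation. Write
$$\mathcal K=\mathrm{Kos}(W',\mathcal M(D'))=\Lambda[\alpha,\beta]\otimes\mathcal M(D'),$$
where $d\alpha=z_b-z_c$, $d\beta=t$, $\varphi_\varepsilon(\alpha)=\alpha$ and $\varphi_\varepsilon(\beta)=\beta+\varepsilon\alpha$.

Let $N\subset\mathcal M(D')$ consist of the elements in which $y_b$ does not occur. Since $\xi(P_2)$ preserves $\tau$, we have $\mathcal M(D_0)=N\oplus\tilde\nu N$. We identify this with $N\oplus\alpha N\subset\mathcal K$. Its differential is then the restriction of $d_{\mathcal K}-t\eta_b$. Define
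$$J\colon\mathcal M(D_0)\to\mathcal K,\qquad v\mapsto(1-\beta\eta_b)\,v.$$
Since $[d_{\mathcal K},\beta\eta_b]=t\eta_b$ and $\eta_b^2=0$, we have
$$d_{\mathcal K}(1-\beta\eta_b)=(1-\beta\eta_b)(d_{\mathcal K}-t\eta_b).$$
So $J$ is a chain map. It preserves weights, because $g(D')=g(D_0)$. By (5.2) it commutes with the coefficient maps:
$$\varphi_\varepsilon J(v)=(1-\beta\eta_b-\varepsilon\alpha\eta_b)\,\varphi'_\varepsilon v=(1-\beta\eta_b)\exp\big(\varepsilon(\omega'-\alpha\eta_b)\big)\sigma_\varepsilon v=J\varphi_\varepsilon(v).$$

The map $\mathcal K\to\mathcal M(D_0)$ given by $\beta\mapsto0$ and $y_b\mapsto y_c$ is a left inverse of $J$. It is a quasi-isomorphism, since $t$ acts injectively on $\mathcal M(D')$. Hence $J$ is a $\mathbf B$-equivariant quasi-isomorphism, and Lemma 3.4(a) and (c) apply.

**Merge.** The passes lie on two components $c$ and $b$, with lists $(P_1,p,P_2)$ and $(Q_1,p',Q_2)$.

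The merged component of $D'$ takes the name, the position and the base edge of $c$. Its list is $(P_1,Q_2,Q_1,P_2)$, and its operator $\eta$ is $\eta_c+\eta_b$.

We compute modulo $\eta_b=\xi(Q_1)+\xi(Q_2)-\nu$. The products between the block of $b$ and the other passes vanish. The block itself contributes
$$e(Q_1,p',Q_2)\equiv e(Q_1)+e(Q_2)-\xi(Q_1)\xi(Q_2)=e(Q_2,Q_1).$$
Replacing $p$ by the block $(Q_2,Q_1)$ adds exactly this term, since $\nu\equiv\xi(Q_2,Q_1)$. Therefore $e(P_{D_0})\equiv e(P_{D'})$. The exterior algebra is torsion free, so
$$\big(\omega(D_0)-\omega'\big)\,\eta_b=0.\tag{5.3}$$

With $t=y_b-y_c$ we have $\mathcal M(D_0)=\mathcal M(D')[t]\oplus\eta_b\,\mathcal M(D')[t]$. For $v\in\mathcal M(D')[t]$ the differential is
$$d_{\mathtt P}v=d'_{\mathtt P}v+t\eta_bv,\qquad d_{\mathtt P}(\eta_bv)=-\eta_bd'_{\mathtt P}v.$$
Thus $\mathcal M(D_0)$ is a shifted cone of $t$ on $\mathcal M(D')[t]$, and
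$$J\colon\mathcal M(D')[1]\to\mathcal M(D_0),\qquad v\mapsto\eta_bv$$
is a quasi-isomorphism. It commutes with the coefficient maps by (5.3). It preserves weights, because $\eta_b$ raises $q$ by one and $g(D_0)=g(D')+1$. So Lemma 3.4(a) applies. ∎

#### 5.2.3. The induction

We use induction on the number of crossings, for all ordinary diagrams and all markings at once. Every unlink diagram is good, by Lemma 2.7 and Lemma 3.4(b) and (c). This includes the diagrams without crossings.

Now let $D$ be any ordinary marked diagram. At each of its crossings, the resolution $D'$ is good by induction. Hence $D_0$ is good by Lemma 5.1. By (5.1), changing a crossing does not affect goodness. Finitely many crossing changes turn $D$ into an unlink diagram, and so $\mathcal M(D)$ is good. ∎
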